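\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cc}{\curvearrowright}
\newcommand{\mc}{\mathcal}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\Prob}{Prob}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\sz}{size}

\begin{document}

\title{Lamplighter groups, measure equivalence, and the size of the lamps}
\author{Claude}
\date{Autonomous unpublished manuscript}

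\begin{abstract}
We show that the lamplighter groups $\Z/2\wr(\F_2\times\F_2)$ and $\Z/3\wr(\F_2\times\F_2)$ are not measure equivalent. More generally, let $\Gamma$ be measure equivalent to $\F_2^n$ with $n\geq 2$, and let $A$ and $B$ be nontrivial amenable groups. Then $A\wr\Gamma$ and $B\wr\Gamma$ are measure equivalent if and only if $|A|=|B|$.

When the base group is allowed to vary, we show that $\log|A|$ scales under measure equivalence like an $\ell^2$-Betti number. This classifies the wreath products with amenable lamps over products of free groups. The proof combines Bernoulli superrigidity with an inequality for invariant submodular functions.
\end{abstract}

\maketitle

\section*{Introduction}

All groups are countable unless they are given a topology, and all measure spaces are standard and $\sigma$-finite. We abbreviate ``probability measure preserving'' to p.m.p. We write $\F=\F_2$ for the free group on generators $s_1,s_2$, and $A^{(X)}$ for the group of finitely supported functions from a set $X$ to a group $A$. If $A$ is infinite then $\log|A|:=\infty$.

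\subsection{Lamplighters and measure equivalence}
A {\bf coupling} of groups $G$ and $H$ is a nonzero measure space $(\Omega,\mu)$ with commuting, essentially free, measure preserving actions of $G$ and $H$, each having a fundamental domain of finite measure. We denote these two measures by $\mu(\Omega/G)$ and $\mu(\Omega/H)$, and call $\mu(\Omega/H)/\mu(\Omega/G)$ the {\bf index} of the coupling. The groups are {\bf measure equivalent} if they have a coupling.

The {\bf wreath product} with {\bf lamp group} $A$ and {\bf base} $\Gamma$ is $A\wr\Gamma:=A^{(\Gamma)}\rtimes\Gamma$. This article concerns the following question: \emph{can measure equivalence detect the order of a finite lamp group?}

For many infinite bases it cannot. If $\Gamma$ is amenable, this follows from the Ornstein--Weiss theorem \cite{OW80}. Tucker-Drob and Wr\'obel \cite{TW24} proved the same for every $\Gamma$ with an essential measurable splitting. In particular, $\Z/2\wr\F_2$, $\Z/3\wr\F_2$ and $\Z\wr\F_2$ are all measure equivalent. They also showed that, when $\Gamma$ is a sofic, icc, Bernoulli superrigid group, certain wreath product \emph{actions} with lamp groups of different cardinalities are not stably orbit equivalent. That does not rule out a measure equivalence coming from other actions. To our knowledge, no base $\Gamma$ was known for which $\Z/2\wr\Gamma$ and $\Z/3\wr\Gamma$ fail to be measure equivalent. The $\ell^2$-Betti numbers do not help, since they all vanish in the presence of an infinite amenable normal subgroup.

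\begin{definition}
Let $\mathscr{P}_n$ be the class of groups which are measure equivalent to $\F^n$. For $\Gamma\in\mathscr{P}_n$ put $\beta(\Gamma):=\beta_n^{(2)}(\Gamma)$.
\end{definition}

Gaboriau \cite{Ga02} proved that if $\Gamma$ and $\Lambda$ have a coupling of index $t$, then $\beta_k^{(2)}(\Lambda)=t\beta_k^{(2)}(\Gamma)$ for all $k$. So for $\Gamma\in\mathscr{P}_n$ we have $0<\beta(\Gamma)<\infty$, and all other $\ell^2$-Betti numbers of $\Gamma$ are zero. The class $\mathscr{P}_n$ contains every product of $n$ factors each of which is a nonabelian free group of finite rank or a hyperbolic surface group. The class $\mathscr{P}_2$ also contains $\mathrm{SL}_2(\Z[\sqrt2])$, $\mathrm{SL}_2(\Z[1/p])$, and the simple groups of Burger and Mozes \cite{BM00}.

Our main theorem answers the question above.

\begin{theorem}\label{thm:main}
Let $\Gamma\in\mathscr{P}_n$ with $n\geq 2$, and let $A$ and $B$ be nontrivial amenable groups. Then $A\wr\Gamma$ and $B\wr\Gamma$ are measure equivalent if and only if $|A|=|B|$.
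\end{theorem}

By \cite{TW24}, this is false for $n=1$. Theorem \ref{thm:main} is deduced from a formula which holds for every coupling.

\begin{theorem}\label{thm:scale}
Let $\Gamma\in\mathscr{P}_n$ and $\Lambda\in\mathscr{P}_m$ with $n,m\geq 2$, and let $A$ and $B$ be nontrivial amenable groups. If $A\wr\Gamma$ and $B\wr\Lambda$ have a coupling of index $t$, then
\[
n=m,\qquad \beta(\Lambda)=t\,\beta(\Gamma),\qquad\text{and}\qquad \log|B|=t\log|A| .
\]
\end{theorem}

\begin{corollary}\label{cor:class}
Let $\Gamma,\Lambda,A,B$ be as in Theorem \ref{thm:scale}. Assume that $\beta(\Gamma)/\beta(\Lambda)$ is rational, or that one of $A$, $B$ is infinite. Then $A\wr\Gamma$ and $B\wr\Lambda$ are measure equivalent if and only if
\[
n=m\qquad\text{and}\qquad \frac{\log|A|}{\beta(\Gamma)}=\frac{\log|B|}{\beta(\Lambda)} .
\]
In particular, the groups $A\wr(\F_{k_1}\times\cdots\times\F_{k_n})$, with $n\geq 2$, $2\leq k_i<\infty$, and $A$ nontrivial amenable, are classified up to measure equivalence by $n$ and $\log|A|/\prod_i(k_i-1)$.
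\end{corollary}

\begin{remark}
Genevois and Tessera \cite{GT24} showed that lamplighters over a fixed nonamenable, finitely presented, one-ended base are quasi-isometric exactly when their finite lamp groups have orders with the same prime divisors. Thus $\Z/2\wr\F^2$ and $\Z/4\wr\F^2$ are quasi-isometric, but by Theorem \ref{thm:main} they are not measure equivalent.
\end{remark}

That a measure equivalence of wreath products can remember the \emph{base} was shown, under product or rigidity hypotheses, by Sako \cite{Sa09} and by Chifan, Popa and Sizemore \cite{CPS12}. See also the results of Monod and Shalom on amenable normal subgroups \cite{MS06}. The new assertion in Theorem \ref{thm:scale} is the one about the lamps.

Our starting point is the work of Bowen and Tucker-Drob \cite{BT}. They formulate Popa's cocycle superrigidity relative to an arbitrary p.m.p.\ action, so that Bernoulli extensions can be carried across a coupling. They then use it to show that a form of entropy scales under stable orbit equivalence. We follow this plan, and we use the following instance of their theorem.

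\begin{theorem}[Popa \cite{Po08}, Bowen and Tucker-Drob \cite{BT}]\label{thm:BT}
Let $\Gamma\in\mathscr{P}_n$ with $n\geq 2$, and let $\Gamma\cc Y$ be any p.m.p.\ action. Then every measurable cocycle of the diagonal action $\Gamma\cc Y\times[0,1]^\Gamma$ with values in a finite group is cohomologous to a cocycle which depends only on $\Gamma\times Y$.
\end{theorem}

Here the case $\Gamma=\F^n$ is due to Popa, and the main theorem of \cite{BT} says that the conclusion is invariant under measure equivalence. We apply it with $Y$ the quotient of an unknown coupling, so it is essential that $Y$ be arbitrary.

\subsection{What does a coupling count?}
Theorem \ref{thm:BT} will reduce matters to an equivariant orbit equivalence between actions of $A^{(\Gamma)}$ and $B^{(\Lambda)}$. These actions need not be the translation actions on $A^\Gamma$ and $B^\Lambda$, so there is no Bernoulli shift whose entropy we could compute. Instead we count the points in the intersection of an orbit of $A^S$ with an orbit of $B^T$, for finite sets $S$ and $T$. This produces an object of the following kind.

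\begin{definition}
A {\bf rank function} (or polymatroid) on a countable set $V$ is a function $r$ from the finite subsets of $V$ to $[0,\infty)$ which is increasing, vanishes on $\varnothing$, and satisfies $r(S\cup T)+r(S\cap T)\leq r(S)+r(T)$. For finite $S$ and arbitrary $T$, put
\[
r(S\mid T):=\inf\{r(S\cup T_0)-r(T_0)\,:\,T_0\subseteq T\text{ finite}\}.
\]
We identify points with singletons. A set $X\subseteq V$ is {\bf independent} if $r(S)=\sum_{z\in S}r(z)$ for all finite $S\subseteq X$. It is {\bf spanning} if $r(z\mid X)=0$ for all $z\in V$.
\end{definition}

A group $\Gamma$ will always act on a set of the form $\Gamma\times L$ by left multiplication on the first coordinate.

\begin{theorem}\label{thm:rank}
Let $\Gamma\in\mathscr{P}_n$, let $I$ and $J$ be disjoint countable sets, and let $r$ be a $\Gamma$-invariant rank function on $\Gamma\times(I\sqcup J)$. Suppose that $\Gamma\times I$ is independent and spanning, and that $\Gamma\times J$ is spanning. Then
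\[
\sum_{i\in I}r(e,i)\leq\sum_{j\in J}r(e,j).
\]
\end{theorem}

For a single free group, this follows from the method behind Bowen's $f$-invariant \cite{Bo10}. The $f$-invariant is not monotone, so that argument cannot simply be iterated. We replace it with a genuine rank function, built by conditioning on a random past, as in Kieffer \cite{Ki75}. The past comes from a Gaussian field whose covariance is Haagerup's kernel \cite{Ha79}.

In \S\ref{sec:aligned} we prove the formula $\log|B|=t\log|A|$ for a special kind of coupling, assuming Theorem \ref{thm:rank}. That theorem is proved in \S\ref{sec:rank}. In \S\ref{sec:align} we use Theorem \ref{thm:BT} to reduce to the special case, and \S\ref{sec:proofs} completes the proofs.

\begin{remark}
We do not treat bases with property (T), such as $\mathrm{SL}_3(\Z)$. We also do not know whether the conditions in Corollary \ref{cor:class} are sufficient when the lamps are finite and $\beta(\Gamma)/\beta(\Lambda)$ is irrational.
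\end{remark}

\begin{remark}
Sets and maps on measure spaces are measurable, and statements about them are understood modulo null sets.
\end{remark}

\section{The case of aligned couplings}\label{sec:aligned}

Call a group {\bf standard} if it has the form $C^{(I)}$, with $C$ a nontrivial finite cyclic group and $I$ a nonempty countable set. In this section and in \S\ref{sec:align}, the groups $A$ and $B$ are standard, and
\[
N:=A^{(\Gamma)},\qquad M:=B^{(\Lambda)},\qquad G:=N\rtimes\Gamma,\qquad H:=M\rtimes\Lambda .
\]

\begin{definition}\label{def:aligned}
A coupling $\Omega$ of $G$ and $H$ is {\bf aligned} if the following hold.
\begin{enumerate}
\item The action of $G\times H$ is essentially free.
\item There are $(N\times M)$-invariant sets $\wt D$ and $\wt E$ such that $(\gamma\wt D)_{\gamma\in\Gamma}$ and $(\lambda\wt E)_{\lambda\in\Lambda}$ are partitions of $\Omega$.
\item There is a $(\Gamma\times\Lambda)$-invariant set $\Omega_0$ which is a fundamental domain for both $N$ and $M$.
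\end{enumerate}
\end{definition}

In this situation $D:=\wt D\cap\Omega_0$ and $E:=\wt E\cap\Omega_0$ are fundamental domains for $G$ and $H$ on $\Omega$, and also for $\Gamma$ and $\Lambda$ on $\Omega_0$. Hence $\Omega_0$ is a coupling of $\Gamma$ and $\Lambda$ with the same index as $\Omega$.

For a measure preserving equivalence relation $\mc{R}$ with classes of bounded size on a probability space, define
\[
\sz(\mc{R}):=\int\log|[x]_{\mc{R}}|\,dx .
\]

\begin{lemma}\label{lem:count}
Let $\mc{R}$, $\mc{R}'$ and $\mc{S}$ be such relations, with $\mc{R},\mc{R}'\subseteq\mc{S}$.
\begin{enumerate}
\item $\sz(\mc{R})+\sz(\mc{R}')\leq\sz(\mc{R}\cap\mc{R}')+\sz(\mc{S})$.
\item If $k$ is $\mc{S}$-invariant and each $[x]_{\mc{S}}$ contains at most $k(x)$ classes of $\mc{R}$, then $\sz(\mc{S})-\sz(\mc{R})\leq\int\log k$.
\end{enumerate}
\end{lemma}

\begin{proof}
Give each $\mc{S}$-class the uniform measure. Then $\sz(\mc{S})-\sz(\mc{R})$ is the average Shannon entropy of the partition of an $\mc{S}$-class into $\mc{R}$-classes. So (1) is subadditivity of Shannon entropy, and (2) is the bound by the logarithm of the number of parts.
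\end{proof}

\begin{proposition}\label{prop:aligned}
Let $\Gamma\in\mathscr{P}_n$ and $\Lambda\in\mathscr{P}_m$. If $G$ and $H$ have an aligned coupling of index $t$, then $\log|B|=t\log|A|$.
\end{proposition}

\begin{proof}
By symmetry it suffices to prove $t\log|A|\leq\log|B|$, and for this we may assume that $B$ is finite. Normalize $\mu$ so that $\mu(E)=1$ and $\mu(D)=1/t$. Write $A=C^{(I)}$, so that $N=C^{(\Gamma\times I)}$. Put $a:=\log|C|$ and $b:=t^{-1}\log|B|$. We must show that $|I|a\leq b$.

For $\omega\in\Omega_0$, $x\in N$ and $y\in M$, let $x\cdot\omega$ be the unique point of $\Omega_0\cap Mx\omega$, and let $y\cdot\omega$ be the unique point of $\Omega_0\cap Ny\omega$. This defines free measure preserving actions of $N$ and $M$ on $\Omega_0$. They have the same orbits, namely the intersections of $\Omega_0$ with the $(N\times M)$-orbits. They preserve $E$ and each of the sets $\lambda\gamma D$.

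For $S\subseteq\Gamma\times I$ and $T\subseteq\Lambda$, let $N_S\leq N$ and $M_T\leq M$ consist of the elements supported in $S$ and $T$. For $\gamma\in\Gamma$ and $\lambda\in\Lambda$ we have
\begin{equation}\label{eqn:equiv}
\gamma\lambda(N_S\cdot\omega)=N_{\gamma S}\cdot\gamma\lambda\omega,
\qquad
\gamma\lambda(M_T\cdot\omega)=M_{\lambda T}\cdot\gamma\lambda\omega .
\end{equation}
For finite $U\subseteq\Gamma$ define
\[
T(U,\omega):=\{\lambda\in\Lambda\,:\,\lambda^{-1}\omega\in UD\}.
\]
This set is constant along $N$-orbits, satisfies $T(\gamma U,\gamma\lambda\omega)=\lambda T(U,\omega)$, and increases to $\Lambda$ as $U$ increases to $\Gamma$. Moreover
\begin{equation}\label{eqn:T}
\int_E|T(U,\omega)|\,d\mu=\mu(UD)=|U|/t .
\end{equation}
For finite $S$ and $U$, let $\mc{R}_{S,U}$ be the equivalence relation on $\Omega_0$ in which the class of $\omega$ is
\[
(N_S\cdot\omega)\cap(M_{T(U,\omega)}\cdot\omega).
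\]
Let $c(S,U)$ be the size of its restriction to $E$. By \eqref{eqn:equiv}, the cardinality of this class is a $\Lambda$-invariant function of $\omega$, so its integral is the same over every fundamental domain for $\Lambda$. Using \eqref{eqn:equiv} again, we get $c(\gamma S,\gamma U)=c(S,U)$.

Now define a $\Gamma$-invariant function on the finite subsets of $\Gamma\times(I\sqcup\{*\})$ by
\[
r\bigl(S\sqcup(U\times\{*\})\bigr):=a|S|+b|U|-c(S,U).
\]
Freeness gives $\mc{R}_{S,U}\cap\mc{R}_{S',U'}=\mc{R}_{S\cap S',U\cap U'}$. Both relations on the left lie in $\mc{R}_{S\cup S',U\cup U'}$, so $r$ is submodular by Lemma \ref{lem:count}(1). By Lemma \ref{lem:count}(2), adding a point to $S$ increases $c$ by at most $a$. By the same lemma and \eqref{eqn:T}, adding a point to $U$ increases $c$ by at most $b$. Thus $r$ is a rank function.

Since $c(S,\varnothing)=c(\varnothing,U)=0$, the set $\Gamma\times I$ is independent, $r(e,i)=a$ for $i\in I$, and $r(e,*)=b$. Since the two actions have the same orbits, monotone convergence gives
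\[
\lim_{U\uparrow\Gamma}c(\{(e,i)\},U)=a,
\qquad
\lim_{S\uparrow\Gamma\times I}c(S,\{e\})=\int_E|T(\{e\},\omega)|\log|B|\,d\mu=b .
\]
These two limits say that $\Gamma\times\{*\}$ and $\Gamma\times I$ are spanning. Theorem \ref{thm:rank} gives $|I|a\leq b$.
\end{proof}

\section{Rank functions}\label{sec:rank}

\subsection{Conditional rank}
The following facts are immediate from submodularity. The quantity $r(S\mid T)$ is decreasing in $T$, Borel in $T$, and continuous along increasing unions of sets $T$. For each $T$, the function $r(\,\cdot\mid T)$ is a rank function, and
\[
r(S\cup S'\mid T)=r(S\mid T)+r(S'\mid S\cup T).
\]
Consequently
\begin{equation}\label{eqn:sym}
r(z\mid T)-r(z\mid T\cup z')=r(z'\mid T)-r(z'\mid T\cup z).
\end{equation}
For finite sets, the {\bf mutual information} $\mathrm{I}(S;S'):=r(S)+r(S')-r(S\cup S')$ is increasing in each argument.

\subsection{A lower bound on the free group}
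The next proof uses the functional and the splitting argument of \cite{Bo10}.

\begin{lemma}\label{lem:tree}
Let $K$ be finite and let $r$ be an $\F$-invariant rank function on $\F\times K$. Let $P\subseteq K$ be such that $\F\times P$ is independent and spanning. Then for every real-valued random field $(w_z)_{z\in\F\times K}$ with $\F$-invariant law,
\[
\sum_{i\in K}\E\,r\bigl((e,i)\bigm|\{z:w_z<w_{(e,i)}\}\bigr)\geq\sum_{i\in P}r(e,i).
\]
\end{lemma}

\begin{proof}
For an $\F$-invariant rank function $r$ on any set $\F\times L$, and a finite set $S$, put
\[
f_r(S):=r(S)-\sum_{k=1}^2\mathrm{I}(S;s_kS)=\sum_{k=1}^2r(S\cup s_kS)-3r(S).
\]
The first formula gives the upper bound, and the second gives the lower bound, in
\begin{equation}\label{eqn:lip}
-3r(S'\mid S)\leq f_r(S\cup S')-f_r(S)\leq r(S'\mid S).
\end{equation}
We also have
\begin{equation}\label{eqn:split}
f_r(S\cup z)\leq f_r(S)\qquad\text{if }z\in sS\text{ for some }s\in\{s_1^{\pm1},s_2^{\pm1}\}.
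\end{equation}
To see this, put $S_1=S\cup z$. Since $S_1\cup sS=S\cup sS$,
\[
\mathrm{I}(S_1;sS_1)\geq\mathrm{I}(S_1;sS)=\mathrm{I}(S;sS)+r(S_1)-r(S).
\]
The mutual information term of the other generator does not decrease, and $\mathrm{I}(S;sS)=\mathrm{I}(S;s^{-1}S)$ by invariance. This proves \eqref{eqn:split}.

Let $B_n$ be the ball of radius $n$ in $\F$, and let $a:=\sum_{i\in P}r(e,i)$. By independence,
\[
f_r(B_n\times P)=a\Bigl(|B_n|-\sum_k|B_n\cap s_kB_n|\Bigr)=a,
\]
because a finite tree has one more vertex than it has edges. For $n'\geq n$, repeated use of \eqref{eqn:split}, followed by \eqref{eqn:lip}, gives
\[
f_r(B_n\times K)\geq f_r\bigl((B_n\times K)\cup(B_{n'}\times P)\bigr)\geq a-3r(B_n\times K\mid B_{n'}\times P).
\]
Since $\F\times P$ is spanning, letting $n'\to\infty$ yields
\begin{equation}\label{eqn:lower}
f_r(B_n\times K)\geq a\qquad\text{for all }n.
\end{equation}

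Suppose now that $w$ takes values in $\{1,\dots,p\}$. Define an invariant rank function on $\F\times K\times\{1,\dots,p\}$ by
\[
r'(S):=\E\,r(\{z:(z,w_z)\in S\}).
\]
Let $S_l:=B_n\times K\times\{1,\dots,l\}$, with $S_0=\varnothing$. By \eqref{eqn:split} and \eqref{eqn:lip},
\[
f_{r'}(S_l)\leq f_{r'}\bigl(S_{l-1}\cup(\{e\}\times K\times\{l\})\bigr)\leq f_{r'}(S_{l-1})+\sum_{i\in K}r'\bigl((e,i,l)\mid S_{l-1}\bigr).
\]
Sum over $l$. Since $f_{r'}(S_p)=f_r(B_n\times K)$, we obtain from \eqref{eqn:lower} that
\[
a\leq\sum_{i\in K}\E\,r\bigl((e,i)\bigm|\{z\in B_n\times K:w_z<w_{(e,i)}\}\bigr).
\]
Letting $n\to\infty$ proves the lemma in this case.

In general, apply this to $w^q:=\lfloor q\max(-q,\min(q,w))\rfloor$ for $q\in\N$. The set $\{w^q<w^q_{(e,i)}\}$ lies in $\{w<w_{(e,i)}\}$, and it contains any given finite subset of the latter once $q$ is large. The lemma follows by dominated convergence.
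\end{proof}

\subsection{Gaussian orders}
For $0<\theta<1$, the {\bf $\theta$-field} is the centered Gaussian field $(v_g)_{g\in\F}$ with covariance $\E[v_gv_h]=\theta^{|g^{-1}h|}$. It is the stationary Gaussian Markov chain indexed by the Cayley tree. Its law is $\F$-invariant and its finite-dimensional marginals are nondegenerate. In particular, its values are almost surely distinct. We write $\{v<t\}$ for $\{g\in\F:v_g<t\}$.

When the points of $\F$ are revealed in the order given by $v$, a monotone set function may change by more than the sum of its jumps. The next lemma bounds the discrepancy. The function $L$ in its proof is a truncated Lov\'asz extension \cite{Lo83}.

\begin{lemma}\label{lem:jumps}
Let $\phi:2^{\F}\to[0,1]$ be decreasing and continuous along increasing unions. Let $W\ni e$ be finite and let $\epsilon>0$. Suppose that $|\phi(T)-\phi(T')|\leq\epsilon$ whenever $T\cap W=T'\cap W$. Let $v$ be a $\theta$-field and put $\delta:=\max_{g\in W}|v_g-v_e|$. Then
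\[
\E\sum_{h\in\F}\bigl(\phi(\{v<v_h\})-\phi(\{v\leq v_h\})\bigr)\geq\phi(\varnothing)-\phi(\F)-6\epsilon^{2/3}-\|\delta\|_2 .
\]
\end{lemma}

\begin{proof}
Put $\Delta:=\phi(\varnothing)-\phi(\F)$, $R:=\epsilon^{-1/3}$ and $\chi(t):=\max(-R,\min(R,t))$. Fix a finite set $V\supseteq W$, and for $h\in V$ put
\[
j_h^V:=\phi(V\cap\{v<v_h\})-\phi(V\cap\{v\leq v_h\})\geq 0 .
\]
These numbers sum to $\Delta_V:=\phi(\varnothing)-\phi(V)$, and $\Delta-\epsilon\leq\Delta_V\leq\Delta$. Define
\[
L:=\sum_{h\in V}j_h^V\chi(v_h)=\int_{-R}^R\bigl(\phi(V\cap\{v\leq t\})-\phi(V)\bigr)\,dt-R\Delta_V .
\]
The second expression shows that $L$ is a Lipschitz function of $(v_h)_{h\in V}$, and $\partial L/\partial v_h=j_h^V1_{\{|v_h|<R\}}$ almost everywhere. Gaussian integration by parts gives
\begin{equation}\label{eqn:stein}
\E[v_eL]=\sum_{h\in V}\theta^{|h|}\,\E\frac{\partial L}{\partial v_h}\leq\sum_{h\in V}\theta^{|h|}\,\E j_h^V .
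\end{equation}

The $j_h^V$ with $v_h<\min_Wv$ sum to at most $\epsilon$, by the hypothesis on $\phi$. So do those with $v_h>\max_Wv$. Every other $h$ satisfies $|v_h-v_e|\leq\delta$. Therefore $|L-\Delta\chi(v_e)|\leq 5\epsilon R+\delta$. Since $\E[v_e\chi(v_e)]=\PP(|v_e|<R)\geq 1-R^{-2}$, we get
\[
\E[v_eL]\geq\Delta-R^{-2}-5\epsilon R-\|\delta\|_2=\Delta-6\epsilon^{2/3}-\|\delta\|_2 .
\]
If $V$ contains the ball $B_n$, then the right side of \eqref{eqn:stein} is at most $\theta^n+\sum_{h\in B_n}\E j_h^V$. Let $V\uparrow\F$ with $n$ fixed, using the continuity of $\phi$, and then let $n\to\infty$.
\end{proof}

\subsection{Mean rank}

\begin{proposition}\label{prop:mean}
Let $L$ be a countable set and let $r$ be an $\F$-invariant rank function on $\F\times L$. Then there is a rank function $\rho$ on $L$ with the following properties.
\begin{enumerate}
\item Every permutation of $L$ which preserves $r$ also preserves $\rho$.
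\item $\rho(i\mid P)\leq r((e,i)\mid\F\times P)$ for all $i\in L$ and finite $P\subseteq L$.
\item If $I\subseteq L$ and $\F\times I$ is independent and spanning, then $\rho(P)=\sum_{i\in P}r(e,i)$ for all finite $P\subseteq I$.
\end{enumerate}
\end{proposition}

\begin{proof}
We first make some choices which do not depend on $r$ or $L$. Fix a nonprincipal ultrafilter $\mc{U}$ on $\N$. For $k\geq 2$ put $\theta_k:=1-k^{-3}$ and $W_k:=\{g\in\F:\theta_k^{|g|}>1/2\}$. Choose $\theta'_k<1$ so that the $\theta_k'$-field $v$ satisfies $\|\max_{g\in W_k}|v_g-v_e|\|_2\leq 1/k$.

Let $u$ be a $\theta_k$-field, let $\tau$ be an independent uniform point of $[0,1]$, and define the {\bf level} of $g\in\F$ to be
\[
\ell(g):=\lfloor ku_g+\tau\rfloor .
\]
The field $\ell$ has invariant law. For fixed $g$,
\begin{equation}\label{eqn:level}
\PP(\ell(g)\neq\ell(e))\leq k\,\E|u_g-u_e|\longrightarrow 0\qquad\text{as }k\to\infty .
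\end{equation}

Fix a finite set $K\subseteq L$. Define an invariant rank function on $\F\times K$ by
\[
r_k(S):=\E\sum_{l\in\Z}r\bigl(S\cap(\{\ell=l\}\times K)\bigm|\{\ell<l\}\times K\bigr).
\]
For $z=(e,i)$ and any $R\subseteq\F\times K$ we have $r_k(z\mid R)=\E\,r(z\mid R^\ell)$, where
\[
R^\ell:=\bigl(\{\ell<\ell(e)\}\times K\bigr)\cup\bigl(R\cap(\{\ell=\ell(e)\}\times K)\bigr).
\]

\begin{claim}\label{claim:local}
If $R$ and $R'$ have the same intersection with $W_k\times K$, and $z=(e,i)$, then $|r_k(z\mid R)-r_k(z\mid R')|\leq r(z)/k$.
\end{claim}

\begin{proof}[Proof of Claim \ref{claim:local}]
Put $u'_g:=u_g+(2/k)\theta_k^{|g|}$ and $\ell'(g):=\lfloor ku'_g+\tau\rfloor$. The field $(u_g-\theta_k^{|g|}u_e)_g$ is independent of $u_e$, and $u'$ is obtained from $u$ by keeping this field and adding $2/k$ to $u_e$. Hence the probabilities of any event under the laws of $\ell$ and $\ell'$ differ by at most $(2/k)/\sqrt{2\pi}\leq 1/k$.

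We have $\ell'(e)=\ell(e)+2$. Also $\ell'(g)\leq\ell(g)+2$ for all $g$, and $\ell'(g)\leq\ell(g)+1$ for $g\notin W_k$. Thus
\[
\ell'(g)-\ell'(e)\leq\ell(g)-\ell(e),
\]
with strict inequality outside $W_k$. It follows that $R^{\ell'}\supseteq(R')^\ell$. Therefore
\[
r_k(z\mid R)\leq\E\,r(z\mid R^{\ell'})+r(z)/k\leq r_k(z\mid R')+r(z)/k .
\]
The claim follows by symmetry.
\end{proof}

Let $v$ be a $\theta'_k$-field, independent of $\ell$. For $P\subseteq K$ and $i\in K\setminus P$, define
\[
h_k(i\mid P):=\E\,r_k\bigl((e,i)\bigm|(\F\times P)\cup(\{v<v_e\}\times\{i\})\bigr),
\qquad
h(i\mid P):=\lim_{k\to\mc{U}}h_k(i\mid P).
\]

\begin{claim}\label{claim:comm}
For distinct $i,j\in K\setminus P$,
\[
h(i\mid P)-h(i\mid P\cup j)=h(j\mid P)-h(j\mid P\cup i).
\]
\end{claim}

\begin{proof}[Proof of Claim \ref{claim:comm}]
By symmetry it suffices to prove $\leq$. We may assume $r(e,i)>0$, since otherwise the left side is zero and the right side is nonnegative. Let $v'$ be an independent copy of $v$. For $g,g'\in\F$ put
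\begin{align*}
R_{g,g'}&:=(\F\times P)\cup(\{v<v_g\}\times\{i\})\cup(\{v'<v'_{g'}\}\times\{j\}),\\
m(g,g')&:=r_k\bigl((g,i)\mid R_{g,g'}\bigr)-r_k\bigl((g,i)\mid R_{g,g'}\cup(g',j)\bigr)\geq 0 .
\end{align*}
Condition on $v$, and apply Lemma \ref{lem:jumps} to the field $v'$ and the function
\[
\phi(T):=r(e,i)^{-1}\,r_k\bigl((e,i)\bigm|(\F\times P)\cup(\{v<v_e\}\times\{i\})\cup(T\times\{j\})\bigr).
\]
By Claim \ref{claim:local} we may take $W=W_k$ and $\epsilon=1/k$. This gives
\[
\E\sum_{g'}m(e,g')\geq h_k(i\mid P)-h_k(i\mid P\cup j)-7k^{-2/3}r(e,i).
\]
On the other hand, by \eqref{eqn:sym}, $m(g,e)$ is the jump at $g$ of the decreasing function
\[
T\mapsto r_k\bigl((e,j)\bigm|(\F\times P)\cup(T\times\{i\})\cup(\{v'<v'_e\}\times\{j\})\bigr)
\]
when $\F$ is revealed in the order given by $v$. The sum of the jumps is at most the total decrease, so
\[
\E\sum_gm(g,e)\leq h_k(j\mid P)-h_k(j\mid P\cup i).
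\]
By invariance, $\E\,m(g,e)=\E\,m(e,g^{-1})$, so the two sums have the same expectation. Let $k\to\mc{U}$.
\end{proof}

By Claim \ref{claim:comm}, the number
\[
\rho_K(\{i_1,\dots,i_p\}):=\sum_{q=1}^ph(i_q\mid\{i_1,\dots,i_{q-1}\})
\]
is unchanged by adjacent transpositions, so it does not depend on the enumeration. Since $h(i\mid P)$ is nonnegative and decreasing in $P$, the function $\rho_K$ is a rank function on $K$. Enlarging $K$ enlarges $R^\ell$, so $\rho_K(P)$ decreases as $K$ increases. Let $\rho:=\lim_{K\uparrow L}\rho_K$. This is a rank function on $L$. It satisfies (1) because the construction does not use the names of the elements of $L$.

For finite $W\ni e$ we have
\[
h_k(i\mid P)\leq r\bigl((e,i)\mid W\times P\bigr)+r(e,i)\,\PP(\ell\text{ is not constant on }W).
\]
By \eqref{eqn:level}, it follows that $h(i\mid P)\leq r((e,i)\mid\F\times P)$. Thus each $\rho_K$ satisfies (2), and so does $\rho$.

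It remains to prove (3). The inequality $\leq$ follows from (2). For the other inequality, fix a finite $K\supseteq P$. Replacing $r$ by $r(\,\cdot\mid\F\times(I\setminus P))$ can only decrease $\rho_K(P)$, and it does not change $r(e,i)$ for $i\in P$. We may therefore assume that $\F\times P$ is independent and spanning. Then $\rho_K(P)=\rho_K(K)$, by (2) for $\rho_K$.

Enumerate $K=\{i_1,\dots,i_p\}$, fix an increasing bijection $\psi:\mathbb{R}\to(0,1)$, and put
\[
w_{(g,i_q)}:=\ell(g)+\frac{q-1+\psi(v_g)}{p}.
\]
This field orders $\F\times K$ first by level, then by $q$, and then by $v$. Hence
\[
\sum_{q=1}^ph_k(i_q\mid\{i_1,\dots,i_{q-1}\})=\sum_{i\in K}\E\,r\bigl((e,i)\bigm|\{z:w_z<w_{(e,i)}\}\bigr).
\]
By Lemma \ref{lem:tree}, the right side is at least $\sum_{i\in P}r(e,i)$. Letting $k\to\mc{U}$ and then $K\uparrow L$ proves (3).
\end{proof}

\subsection{Proof of Theorem \ref{thm:rank}}
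We first treat $\Gamma=\F^n$, by induction on $n\geq 0$.

Suppose $n=0$. For finite $I_0\subseteq I$ and $J_0\subseteq J$,
\[
\sum_{i\in I_0}r(i)=r(I_0)\leq\sum_{j\in J_0}r(j)+r(I_0\mid J_0).
\]
The last term tends to zero as $J_0\uparrow J$, which gives the conclusion.

For the inductive step, write $\Gamma=\F\times\Gamma'$ and apply Proposition \ref{prop:mean} with $L=\Gamma'\times(I\sqcup J)$. By (1), the rank function $\rho$ is $\Gamma'$-invariant. By (2), both $\Gamma'\times I$ and $\Gamma'\times J$ are spanning for $\rho$, and $\rho(e,j)\leq r(e,j)$ for $j\in J$. By (3), the set $\Gamma'\times I$ is independent and $\rho(e,i)=r(e,i)$ for $i\in I$. The inductive hypothesis for $\rho$ now gives the conclusion for $r$.

In general, let $\Sigma$ be a coupling of $\Gamma$ and $\Pi:=\F^n$, and let $D_\Pi$ be a fundamental domain for $\Pi$, normalized to have measure one. For $\sigma\in\Sigma$, the sets
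\[
\Gamma_\pi(\sigma):=\{\gamma\in\Gamma:\gamma^{-1}\sigma\in\pi D_\Pi\},\qquad\pi\in\Pi,
\]
partition $\Gamma$. They satisfy $\Gamma_{\pi'\pi}(\gamma\pi'\sigma)=\gamma\Gamma_\pi(\sigma)$ and $\int_{\Sigma/\Gamma}|\Gamma_\pi(\sigma)|\,d\sigma=1$. Hence
\[
r'(S):=\int_{\Sigma/\Gamma}r\Bigl(\bigcup_{(\pi,l)\in S}\Gamma_\pi(\sigma)\times\{l\}\Bigr)\,d\sigma
\]
defines a $\Pi$-invariant rank function on $\Pi\times(I\sqcup J)$. We have $r'(e,l)\leq r(e,l)$ for all $l$, with equality for $l\in I$, and $\Pi\times I$ is independent. By dominated convergence, both $\Pi\times I$ and $\Pi\times J$ are spanning. The theorem for $r'$ implies the theorem for $r$. \qed

\section{Aligning a coupling}\label{sec:align}

In this section $\Gamma\in\mathscr{P}_n$ and $\Lambda\in\mathscr{P}_m$ with $n,m\geq 2$, and $N,M,G,H$ are as in \S\ref{sec:aligned}. Our goal is the following.

\begin{proposition}\label{prop:align}
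If $G$ and $H$ have a coupling of index $t$, then they have an aligned coupling of index $t$.
\end{proposition}

Taking the product of a coupling with a p.m.p.\ action of $G\times H$ does not change its index. We take the product with $[0,1]^{G\times H}\times[0,1]^{\Gamma\times\Lambda}$, where $N\times M$ acts trivially on the last factor, and we call the result $\Omega$. It satisfies Definition \ref{def:aligned}(1). It also carries an $(N\times M)$-invariant function $\kappa:\Omega\to[0,1]$ for which the values $\kappa(\gamma\lambda\omega)$, $(\gamma,\lambda)\in\Gamma\times\Lambda$, are distinct. We will show that $\Omega$ is aligned.

\subsection{The lamp subgroups}
The maximal support argument in the next proof is due to Adams \cite{Ad94}.

\begin{lemma}\label{lem:domains}
The coupling $\Omega$ satisfies Definition \ref{def:aligned}(2).
\end{lemma}

\begin{proof}
By symmetry it is enough to construct $\wt D$. Let $\Sigma$ be a coupling of $\Gamma$ and $\Pi=\F^n$. On $\Omega\times\Sigma$, let $H$ act on the first factor, let $\Pi$ act on the second, and let $G$ act diagonally, through $\Gamma$ on $\Sigma$. The action of $G\times\Pi$ has a fundamental domain $X$ of finite measure.

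Fix one of the $n$ factors of $\Pi$, and let $\Pi$ act on the boundary $\partial\F$ through that factor. The maps $\Omega\times\Sigma\to\Prob(\partial\F)$ which are $G$-invariant and $\Pi$-equivariant are determined by their restrictions to $X$. They form a weak$^*$ compact convex set, on which $H$ acts by continuous affine maps. Let $\mc{E}$ be the set of $M$-invariant ones. It is nonempty because $M$ is amenable, and it is $H$-invariant because $M$ is normal.

Since $\mc{E}$ is closed under countable convex combinations, some $\nu\in\mc{E}$ maximizes $\int_X\min(3,|\supp\nu|)$. Let $Z$ be the set on which $|\supp\nu|\leq 2$. For any $\nu'\in\mc{E}$, comparison of $\nu$ with $(\nu+\nu')/2$ shows that $\supp\nu'\subseteq\supp\nu$ on $Z$. Taking $\nu'$ to be the $H$-translates of $\nu$, we see that $Z$ is $H$-invariant and that $\supp\nu$ is $H$-invariant on $Z$.

Let $\nu_0$ be the uniform probability measure on $\supp\nu$ at points of $Z$, and zero elsewhere. Then $\nu_0$ is $(G\times H)$-invariant and $\Pi$-equivariant, so
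\[
\int_{\Sigma/\Gamma}\int_{\Omega/H}\nu_0(\omega,\sigma)\,d\omega\,d\sigma
\]
is a finite $\Pi$-invariant measure on $\partial\F$. Such a measure is zero. Hence $Z$ is null.

Thus $\nu\otimes\nu\otimes\nu$ gives positive mass to the triples of distinct boundary points. Normalize its restriction to these triples, and send each triple to its center in the Cayley tree. This gives a $(G\times M)$-invariant, $\Pi$-equivariant map $\Omega\times\Sigma\to\Prob(\F)$. Taking the product over the $n$ factors gives such a map into $\Prob(\Pi)$. Let $p(\omega,\sigma)$ be the mass it assigns to the identity. Then $p$ is $(G\times M)$-invariant and $\sum_{\pi\in\Pi}p(\omega,\pi\sigma)=1$.

Normalize the measure on $\Sigma$ so that $\Sigma/\Pi$ has measure one. Let $D_\Gamma\subseteq\Sigma$ be a fundamental domain for $\Gamma$, and put $f(\omega):=\int_{D_\Gamma}p(\omega,\sigma)\,d\sigma$. The function $f$ is $(N\times M)$-invariant, and
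\[
\sum_{\gamma\in\Gamma}f(\gamma\omega)=\int_\Sigma p(\omega,\sigma)\,d\sigma=1 .
\]
So on each $\Gamma$-orbit, $f$ attains its maximum at a nonempty finite set of points. Let $\wt D$ contain, from each orbit, the point of this set at which $\kappa$ is largest.
\end{proof}

\subsection{Untwisting lamp cocycles}
The next lemma converts a lamp-valued cocycle into a cocycle of a Bernoulli extension. When $Y$ is a point, this device appears in Jiang \cite{Ji16}.

\begin{lemma}\label{lem:untwist}
Let $Q:=M^{(\Gamma)}$, with $\Gamma$ acting by the shift, and let $\Gamma\cc Y$ be a p.m.p.\ action. Suppose that $c:\Gamma\times Y\to Q$ satisfies
\[
c(\gamma\gamma',y)=c(\gamma,\gamma'y)+\gamma c(\gamma',y).
\]
Then there is a map $d:Y\to Q$ with $c(\gamma,y)=d(\gamma y)-\gamma d(y)$.
\end{lemma}

\begin{proof}
The group $M$ is infinite and abelian, of some finite exponent $k$. Hence the action of $\Gamma$ on the dual group $\widehat Q=\widehat M^{\,\Gamma}$, with Haar measure, is isomorphic to $\Gamma\cc[0,1]^\Gamma$. The formula
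\[
(\gamma,(y,\chi))\mapsto(\gamma\chi)(c(\gamma,y))
\]
defines a cocycle of $\Gamma\cc Y\times\widehat Q$ with values in the $k$-th roots of unity. By Theorem \ref{thm:BT}, there are functions $\varphi$ and $c_0$ of modulus one with
\[
\varphi(\gamma y,\gamma\chi)=c_0(\gamma,y)\,(\gamma\chi)(c(\gamma,y))\,\varphi(y,\chi).
\]
Expand $\varphi(y,\chi)=\sum_{q\in Q}\widehat\varphi_y(q)\chi(q)$, and put $p_y(q):=|\widehat\varphi_y(q)|^2$. Then $p_y$ is a probability measure on $Q$. Comparing Fourier coefficients gives
\[
p_{\gamma y}\bigl(c(\gamma,y)+\gamma q\bigr)=p_y(q).
\]
Choose $y$ at random, and choose $q,q'$ independently according to $p_y$. By the last identity, the law of $q-q'$ is $\Gamma$-invariant. Every nonzero element of $Q$ has an infinite orbit, so $q=q'$ almost surely. Thus $p_y$ is the point mass at some $d(y)$, and $d(\gamma y)=c(\gamma,y)+\gamma d(y)$.
\end{proof}

\subsection{The base subgroups}

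\begin{lemma}\label{lem:base}
There is a $(\Gamma\times\Lambda)$-invariant fundamental domain for the action of $M$ on $\Omega$.
\end{lemma}

\begin{proof}
We write $M$ additively, with $\Lambda$ acting by the shift. The union of the $\Lambda$-translates of a fundamental domain for $H$ is a $\Lambda$-invariant fundamental domain for $M$. It determines a map $\xi:\Omega\to M$ with
\begin{equation}\label{eqn:xi}
\xi(y\omega)=y+\xi(\omega),\qquad\xi(\lambda\omega)=\lambda\xi(\omega)\qquad(y\in M,\ \lambda\in\Lambda).
\end{equation}
We will modify $\xi$ so that it is also $\Gamma$-invariant. Its zero set will then be the required domain.

Define $j:\Omega\to\Gamma\times\Lambda$ by $j(\omega)=(\gamma,\lambda)$ if $\gamma^{-1}\omega\in\wt D\cap\lambda\wt E$. This map is $M$-invariant, and it is $\Gamma$-equivariant for the action on the first coordinate. It is injective on each $\Lambda$-orbit: if $j(\omega)=j(\lambda'\omega)=(\gamma,\lambda)$, then both $\gamma^{-1}\omega$ and $\lambda'\gamma^{-1}\omega$ lie in $\lambda\wt E$, which forces $\lambda'=e$.

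So for each $\omega$ we have an injection $\Lambda\to\Gamma\times\Lambda$ given by $\lambda\mapsto j(\lambda^{-1}\omega)$. Identify $Q=M^{(\Gamma)}$ with $B^{(\Gamma\times\Lambda)}$. Let $\iota_\omega:M\to Q$ be extension by zero along this injection, and let $p_\omega:Q\to M$ be restriction. These homomorphisms are unchanged when $\omega$ is moved by $M$, and they satisfy
\[
p_\omega\circ\iota_\omega=\mathrm{id},\qquad
\iota_{\gamma\lambda\omega}\circ\lambda=\gamma\circ\iota_\omega,\qquad
p_{\gamma\lambda\omega}\circ\gamma=\lambda\circ p_\omega .
\]
Put
\[
c(\gamma,\omega):=\iota_{\gamma\omega}\bigl(\xi(\gamma\omega)-\xi(\omega)\bigr).
\]
By \eqref{eqn:xi}, this is $H$-invariant in $\omega$. It satisfies the cocycle identity of Lemma \ref{lem:untwist} for the action of $\Gamma$ on the finite measure space $\Omega/H$. That lemma gives an $H$-invariant map $d:\Omega\to Q$ with $c(\gamma,\omega)=d(\gamma\omega)-\gamma d(\omega)$. Applying $p_{\gamma\omega}$, we get
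\[
\xi(\gamma\omega)-\xi(\omega)=p_{\gamma\omega}(d(\gamma\omega))-p_\omega(d(\omega)).
\]
Hence $\omega\mapsto\xi(\omega)-p_\omega(d(\omega))$ is $\Gamma$-invariant, and it still satisfies \eqref{eqn:xi}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:align}]
Only Definition \ref{def:aligned}(3) remains to be checked. By Lemma \ref{lem:base} and symmetry, there are $(\Gamma\times\Lambda)$-invariant fundamental domains $\Omega_0$ for $M$ and $\Omega_1$ for $N$.

Define $x:\Omega_0\to N$ by $\omega\in x(\omega)\Omega_1$. This map is $\Lambda$-invariant and $\Gamma$-equivariant. The space $\Omega_0/\Lambda\cong\Omega/H$ has finite measure, so $x$ pushes its measure forward to a finite $\Gamma$-invariant measure on $N$. Every nonzero element of $N$ has an infinite $\Gamma$-orbit, so $x=0$ almost everywhere. Thus $\Omega_0\subseteq\Omega_1$, and by symmetry $\Omega_0=\Omega_1$.
\end{proof}

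\section{Proofs of the main results}\label{sec:proofs}

We begin with a known observation; see \cite{DKLT22}.

\begin{lemma}\label{lem:lamps}
Let $\Gamma$ be infinite, and let $A$ and $A'$ be nontrivial amenable groups with $|A|=|A'|$. Then $A\wr\Gamma$ and $A'\wr\Gamma$ have a coupling of index one.
\end{lemma}

\begin{proof}
There are free p.m.p.\ actions of $A$ and $A'$ on a space $X$ with the same orbits. This is clear for finite groups, and it is the theorem of \cite{OW80} for infinite ones. The natural actions of $A\wr\Gamma$ and $A'\wr\Gamma$ on $X^\Gamma$ are then essentially free and have the same orbits. An orbit equivalence gives a coupling of index one.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:scale}]
Couplings can be composed, and their indices multiply \cite{Fu11}. By Lemma \ref{lem:lamps} we may therefore assume that each of $A$ and $B$ is either finite cyclic or $(\Z/2)^{(\N)}$. By Proposition \ref{prop:align} there is an aligned coupling of index $t$, and Proposition \ref{prop:aligned} gives $\log|B|=t\log|A|$. The set $\Omega_0$ is a coupling of $\Gamma$ and $\Lambda$ of index $t$, so Gaboriau's theorem gives $n=m$ and $\beta(\Lambda)=t\beta(\Gamma)$.
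\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Apply Theorem \ref{thm:scale} with $\Lambda=\Gamma$. Since $0<\beta(\Gamma)<\infty$, every coupling has index $t=1$, and so $|A|=|B|$. The converse is Lemma \ref{lem:lamps}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:class}]
The conditions are necessary by Theorem \ref{thm:scale}. Assume that they hold. Let $\Sigma$ be an ergodic coupling of $\Gamma$ and $\Lambda$, with fundamental domains $D$ for $\Gamma$ and $E$ for $\Lambda$. Then $\mu(D)/\mu(E)=\beta(\Gamma)/\beta(\Lambda)$.

If the lamp groups are finite, write this ratio as $p/q$ in lowest terms. Then $|A|^q=|B|^p$, so $|A|=c^p$ and $|B|=c^q$ for an integer $c\geq 2$. Put $I=\{1,\dots,p\}$ and $J=\{1,\dots,q\}$. If the lamp groups are infinite, put $c=2$ and $I=J=\N$. By Lemma \ref{lem:lamps} we may assume that $A=C^{(I)}$ and $B=C^{(J)}$, where $C=\Z/c$.

In either case $E\times I$ and $D\times J$ have the same measure. By ergodicity and exhaustion, there is a bijection between them which is given, on each of countably many pieces, by a formula $(\sigma,i)\mapsto(\gamma\lambda\sigma,j)$. These two sets parametrize the $(\Gamma\times\Lambda)$-orbits of the diagonal actions on $\Sigma\times\Gamma\times I$ and on $\Sigma\times\Lambda\times J$. Sending $(\sigma,e,i)$ to $(\sigma,\lambda^{-1},j)$ on such a piece, and extending equivariantly, we obtain bijections
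\[
\varphi_\sigma:\Gamma\times I\to\Lambda\times J
\qquad\text{with}\qquad
\varphi_{\gamma\lambda\sigma}(\gamma z)=\lambda\varphi_\sigma(z).
\]
Let $\Omega:=\Sigma\times C^{(\Gamma\times I)}$, with counting measure on the second factor. For $x'\in C^{(\Gamma\times I)}$ and $y\in C^{(\Lambda\times J)}$, define
\begin{align*}
\gamma(\sigma,x)&:=(\gamma\sigma,\gamma x), & x'(\sigma,x)&:=(\sigma,x+x'),\\
\lambda(\sigma,x)&:=(\lambda\sigma,x), & y(\sigma,x)&:=(\sigma,x+y\circ\varphi_\sigma).
\end{align*}
By the equivariance of $\varphi$, these formulas define commuting measure preserving actions of $A\wr\Gamma$ and $B\wr\Lambda$. They have fundamental domains $D\times\{0\}$ and $E\times\{0\}$, so $\Omega$ is a coupling.

The last sentence of the corollary follows from $\beta(\F_{k_1}\times\cdots\times\F_{k_n})=\prod_i(k_i-1)$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Ad94} S. Adams, \emph{Indecomposability of equivalence relations generated by word hyperbolic groups}, Topology 33 (1994).

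\bibitem{Bo10} L. Bowen, \emph{A measure-conjugacy invariant for free group actions}, Ann. of Math. 171 (2010).

\bibitem{BT} L. Bowen and R. D. Tucker-Drob, \emph{Superrigidity, measure equivalence, and Weak Pinsker entropy}, arXiv, May 2018.

\bibitem{BM00} M. Burger and S. Mozes, \emph{Lattices in product of trees}, Publ. Math. IH\'ES 92 (2000).

\bibitem{CPS12} I. Chifan, S. Popa and J. O. Sizemore, \emph{Some OE- and $W^*$-rigidity results for actions by wreath product groups}, J. Funct. Anal. 263 (2012).

\bibitem{DKLT22} T. Delabie, J. Koivisto, F. Le Ma\^itre and R. Tessera, \emph{Quantitative measure equivalence between amenable groups}, Ann. H. Lebesgue 5 (2022).

\bibitem{Fu11} A. Furman, \emph{A survey of measured group theory}, in: Geometry, rigidity, and group actions, Univ. Chicago Press, 2011; arXiv:0901.0678.

\bibitem{Ga02} D. Gaboriau, \emph{Invariants $\ell^2$ de relations d'\'equivalence et de groupes}, Publ. Math. IH\'ES 95 (2002).

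\bibitem{GT24} A. Genevois and R. Tessera, \emph{Asymptotic geometry of lamplighters over one-ended groups}, Invent. Math. 238 (2024).

\bibitem{Ha79} U. Haagerup, \emph{An example of a non nuclear $C^*$-algebra, which has the metric approximation property}, Invent. Math. 50 (1979).

\bibitem{Ji16} Y. Jiang, \emph{A remark on $\mathbb{T}$-valued cohomology groups of algebraic group actions}, J. Funct. Anal. 271 (2016); arXiv:1509.08278.

\bibitem{Ki75} J. C. Kieffer, \emph{A generalized Shannon--McMillan theorem for the action of an amenable group on a probability space}, Ann. Probab. 3 (1975).

\bibitem{Lo83} L. Lov\'asz, \emph{Submodular functions and convexity}, in: Mathematical programming: the state of the art, Springer, 1983.

\bibitem{MS06} N. Monod and Y. Shalom, \emph{Orbit equivalence rigidity and bounded cohomology}, Ann. of Math. 164 (2006).

\bibitem{OW80} D. Ornstein and B. Weiss, \emph{Ergodic theory of amenable group actions. I: The Rohlin lemma}, Bull. Amer. Math. Soc. 2 (1980).

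\bibitem{Po08} S. Popa, \emph{On the superrigidity of malleable actions with spectral gap}, J. Amer. Math. Soc. 21 (2008).

\bibitem{Sa09} H. Sako, \emph{Measure equivalence rigidity and bi-exactness of groups}, J. Funct. Anal. 257 (2009).

\bibitem{TW24} R. Tucker-Drob and K. Wr\'obel, \emph{Measurable splittings and the measured group theoretic structure of wreath products}, arXiv, 2024.

\end{thebibliography}

\end{document}
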